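# The evolving voter model on sparse graphs: finite-systems scheme and complete clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the rewire-to-same evolving voter model on an Erdős–Rényi graph with $n$ vertices and fixed mean degree $\lambda$. At each step an endpoint of a discordant edge either adopts the opinion of the other endpoint or, with probability $\alpha$, redirects the edge to a random vertex that shares its own opinion. Durrett et al. conjectured in 2012 that this model has a phase in which the minority opinion has vanishing density when the evolution stops. We prove that this phase exists, and that it contains all $(\alpha,\lambda)$ for which $\alpha^2(1-\alpha)\lambda$ exceeds an absolute constant. There the final minority has size at most $n^{1-c}$, and the trapping time divided by $n^2$ converges in law to a Brownian exit time. The vertices that see no disagreement resemble a *seed-bank*, which the rewiring wakes up fast enough to prevent premature trapping.

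## 1 Introduction

Section 1.1 states the goal, Section 1.2 defines the model, and Section 1.3 reviews earlier work. The results are in Section 2. Section 3 contains preparations and Section 4 the proofs.

### 1.1 Goal

The *finite-systems scheme* of Cox and Greven [CG90] describes a large finite system through one slowly moving martingale, the macroscopic variable. Greven and den Hollander [GH22] established the scheme for populations with a seed-bank. They also found that, when the seed-bank is large, fixation of the active population need not be final, because dormant individuals wake up and undo it. The system is trapped only once the dormant population has clustered as well.

We consider the scheme for a model in which opinions and graph influence each other, and in which a similar effect occurs. The system is trapped as soon as the graph separates the two opinions, which could happen at any value of the macroscopic variable. Our findings, for fixed and sufficiently large mean degree, are as follows.

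- Once few discordant edges remain, the quiet vertices act as a seed-bank and restart the evolution. Hence the system reaches *complete clustering*: one opinion takes all but $o(n)$ vertices.
- The macroscopic variable runs until it hits $0$ or $1$, and this identifies the limit law of the trapping time.

No theorem of [GH22] is used, and the proofs are self-contained.

### 1.2 Voting and rewiring

Fix $\alpha,u\in(0,1)$ and $\lambda>0$. The initial graph is $G(n,\lambda/n)$, and $m$ denotes its number of edges. The initial opinions $\eta_0(x)\in\{0,1\}$ are i.i.d. with mean $u$, independently of the graph. An edge is *discordant* if its endpoints disagree and *concordant* otherwise. Let $D_t$ be the number of discordant edges after $t$ steps.

A *step* chooses a discordant edge and an orientation $(x,y)$ of it, both uniformly.

- With probability $1-\alpha$, the vertex $x$ *flips* along the edge, i.e., adopts the opinion of $y$.
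- With probability $\alpha$, the edge is *rewired*. It is detached from $y$ and attached to a uniformly chosen vertex $z\ne x$ with the opinion of $x$. We call $x$ the *root* and $z$ the *target*.

Let $\mu_t$ be the number of vertices holding the minority opinion. As in [BS17], multiple edges are allowed, and the evolution stops at the *trapping time*
$$\tau=\min\{t:\ D_t=0\text{ or }\mu_t\le1\}.$$
Each rewiring lowers $D_t$ by exactly one, and $m$ is conserved.

We sometimes use the continuous-time version with the same jump chain. In it, each oriented discordant edge produces a flip at rate $1$ and a rewiring at rate $r=\alpha/(1-\alpha)$.

### 1.3 Earlier work

The rewiring rule is due to Holme and Newman [HN06]. Durrett et al. [D+12] studied the above model by simulation and heuristics, together with the *rewire-to-random* variant, in which the target is uniform among all vertices. For rewire-to-same they conjectured a critical value $\alpha_c$ such that
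$$\mu_\tau/n\to0\qquad\text{for }0<\alpha<\alpha_c. \tag{1.1}$$
For rewire-to-random they conjectured a positive limit. Their heuristics appeal to [CG90]; see also [BDZ15, Section 1].

The closest rigorous result is that of Basu and Sly [BS17], for the dense graph $G(n,\frac12)$ with $1-\alpha=\beta/n$. For small $\beta$ the graph splits rapidly. For every $\varepsilon>0$ and $\beta>\beta_*(\varepsilon)$, the minority falls to $\varepsilon n$ before trapping. Since the threshold depends on $\varepsilon$, this does not yield (1.1) for any fixed $\beta$, and they leave (1.1) open. They also prove that a positive minority survives under rewire-to-random.

Basak, Durrett and Zhang [BDZ15] extended the rapid splitting and the positive minority, for rewire-to-random, to mean degree $n^a$. For sparse graphs, a diffusion limit is known when the rewiring does not depend on the opinions [A+25]. We know of no published proof of (1.1) for any parameter values.

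Two standard devices appear below: deferred decisions, and the peeling of locally sparse graphs. Controlling the evolving graph up to a stopping time is also the approach of [BS17], although the properties controlled here are different.

## 2 Results: Finite-systems scheme

Section 2.1 identifies the macroscopic variable and Section 2.2 states the theorems. Section 2.3 lists what remains open.

### 2.1 Macroscopic variable and time scale

Put $\theta_t=n^{-1}\sum_x\eta_t(x)$. Each step changes $n\theta_t$ by $+1$ or $-1$ with probability $(1-\alpha)/2$ each, whatever the graph. Hence
$$n\theta_t=S_{t\wedge\tau} \tag{2.1}$$
for a lazy simple random walk $S$. The natural time scale is therefore $\beta_n=n^2/(1-\alpha)$, and the problem is to locate $\tau$.

### 2.2 Complete clustering

**Theorem 2.1 [Vanishing minority].** *There are absolute constants $\beta_0<\infty$ and $c_0>0$ such that, if*
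$$\alpha^2(1-\alpha)\lambda\ge\beta_0, \tag{2.2}$$
*then for every $u\in(0,1)$,*
$$\lim_{n\to\infty}\mathbb P\big(\mu_\tau\le n^{1-c_0}\big)=1.$$

The proof gives $\beta_0=4\cdot10^7$ and $c_0=10^{-8}$. Neither value has been optimised.

**Trapping time.** Let $\Theta$ be a standard Brownian motion started at $u$, and let $\mathfrak T$ be its hitting time of $\{0,1\}$.

**Theorem 2.2 [Scaling limit].** *Under (2.2),*
$$\Big(\big(\theta_{\lfloor s\beta_n\rfloor}\big)_{s\ge0},\ \tau/\beta_n\Big)\Longrightarrow\Big(\big(\Theta(s\wedge\mathfrak T)\big)_{s\ge0},\ \mathfrak T\Big).$$
*In particular, opinion $1$ wins with probability tending to $u$. Moreover, $\mathbb E[\tau]\sim u(1-u)\beta_n$.*

**Comments.** Condition (2.2) holds for every $\alpha\in(0,1)$ once $\lambda$ is large. For fixed large $\lambda$ it allows $1-\alpha$ to be of order $1/\lambda$, the scale of the transition in [BS17].

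The conclusion fails at $\alpha=0$, where about $e^{-\lambda}n$ isolated vertices keep their initial opinions. Thus the rewiring itself is what removes the minority. For the same reason, expansion of the graph cannot be the explanation: a small minority could sit entirely on isolated vertices.

**Explanation.** The following heuristic guides the proof. Suppose that trapping is near, so that almost all vertices are quiet. A vertex $x$ of large degree that acquires opinion $1$ among $0$'s passes it to about one neighbour before flipping back. This is a critical branching mechanism.

While $x$ has opinion $1$, however, it also attaches edges to random $1$'s. These are almost always dormant, and with probability of order $\alpha$ one of them later returns opinion $1$ to $x$. The branching thus becomes supercritical. The gain does not depend on how many $1$'s there are, because targets are chosen within the opinion of the root.

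### 2.3 Open problems

We do not prove the whole conjecture of [D+12]. The following remain open.

- (A) Does (1.1) hold for small $\lambda$, such as the simulated value $\lambda=4$? Does it hold for arbitrarily small $\alpha>0$ at fixed $\lambda$?
- (B) Is there a sharp threshold $\alpha_c$?
- (C) Does the system on time scale $\beta_n$ move through a family of local equilibria? This is the other half of the finite-systems scheme.

## 3 Preparation: Preservation of regularity

Section 3.1 defines a class of regular states. Sections 3.2–3.4 show that the evolution stays in this class while the minority is not too small.

### 3.1 Regular states

Put
$$L=\lceil n^{10^{-7}}\rceil,\qquad k_j=\lceil n^{1/100}\rceil L^{4j}\quad(0\le j\le201),\qquad \Delta=k_{201},\qquad N=\lfloor n/\Delta^2\rfloor .$$
Throughout, $n$ is large, so that $n^{1/100}\le\Delta\le n^{1/99}$. Constants $c,C$ depend only on $\alpha$ and $\lambda$. We write *w.h.p.* for probability $1-o(1)$, and *w.o.p.* for probability $1-O(n^{-A})$ for every $A$. Let $e(S)$ be the number of edges inside $S$, counted with multiplicity.

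**Definition 3.1 [Regular states].** A state is *regular* if:

- (R1) $\lambda n/3\le m\le\lambda n$;
- (R2) all degrees are at most $\Delta$;
- (R3) $e(S)\le400|S|$ whenever $|S|\le2N$;
- (R4) the minority has more than $n/L$ vertices.

Let $\sigma=\min\{t:\mu_t\le n/L\}$.

**Proposition 3.2 [Preservation].** *W.h.p. the state is regular at all times $t\le\tau\wedge n^3$ with $t<\sigma$.*

In the rest of Section 3 the chain is stopped at $\tau\wedge\sigma\wedge n^3$. *Index $i$* refers to the graph after $i$ rewirings. Given the past and the root, any fixed vertex is the target with probability at most $2L/n$. W.h.p. (R1) holds and all initial degrees are at most $L$.

### 3.2 Turnover of edges

Each edge has two *ends*. A rewiring keeps the end at the root, destroys the other end, and creates a new end at the target.

**Lemma 3.3 [Turnover].** *W.o.p. the following hold.*

(a) *For every integer $W\ge1$, no vertex is the target of more than $4LW$ out of any $Wn$ consecutive rewirings.*

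(b) *No end survives $L$ rewirings of its edge.*

(c) *Let $k\in\{k_0,\dots,k_{201}\}$. Consider a period of $Lkn$ consecutive rewirings, and a path of one or two edges that joins distinct vertices $y,y'$ at its start. If $y$ and $y'$ have degree at most $k$ throughout the period, then some edge of the path is rewired during it.*

*Proof.* Each claim involves polynomially many events, so it suffices to bound each of them by $Ce^{-cL}$. For (a) this is Chernoff's bound. For (b), an end survives each rewiring of its edge with conditional probability $\frac12$.

For (c) we use continuous time. Put $b=1/(10k)$ and $h=4rb\le\frac12$. Let $R$ count the rewirings since the start of the period, and let $\xi$ be the indicator that $y$ and $y'$ disagree. Define
$$X=\exp\Big(\frac{bR}{8n}-b\deg(y)\Big)\,(1-h\xi)\,\mathbf 1\{\text{no edge of the path has been rewired}\}.$$
Stop when the degree of $y$ or $y'$ exceeds $k$. Let $d\le k$ be the number of discordant edges at $y$. We bound the contributions to the drift of $X$, divided by $X$.

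- A rewiring of a given edge not incident to $y$ has target $y$ with probability at least $1/(2n)$. On average it multiplies $X$ by at most $e^{b/8n}(1-b/4n)\le1$.
- Rewirings of edges at $y$ occur at rate $2rd$ and multiply $X$ by at most $1+2b$. They contribute at most $4rbd$.
- If $\xi=0$, then flips of $y$ or $y'$ contribute at most $-hd=-4rbd$.
- If $\xi=1$, then such flips contribute at most $2k\cdot2h=16rbk$. In this case some edge of the path is discordant, and its rewiring contributes $-2r$.

Since $20rbk=2r$, the total is at most $0$ in both cases. So $X$ is a nonnegative supermartingale, starting from at most $1$. If (c) fails for this period and path, then $X$ reaches $\frac12e^{L/80-1/10}$. This has probability at most $3e^{-L/80}$. ∎

### 3.3 Sparsity of recent edges

Let $F_i$ be the multigraph consisting of the initial edges and of all edges created by the rewirings with numbers in $(i-2L\Delta n,\,i]$. Each edge is recorded in the position in which it was created.

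**Lemma 3.4 [Sparsity].** *W.h.p., for every $i$ such that all degrees are at most $\Delta$ up to index $i$, and every $S$ with $|S|\le n/3$,*
$$e_{F_i}(S)\le200\,|S|\,\big(1+\Delta^{5/4}|S|/n\big). \tag{3.1}$$

*Proof.* By Lemma 3.3(a), a vertex carries at most $\Delta+8L^2\Delta$ different ends during the period defining $F_i$. By Lemma 3.3(b), it is therefore the root at most $L^4\Delta$ times.

Fix the start of the period and a nonempty set $S$, and put $s=|S|/n$. Consider the next $L^4\Delta|S|$ rewirings with root in $S$. The number of them with target in $S$ is dominated by a binomial variable with mean $a=2L^5\Delta|S|s$. The number of initial edges in $S$ is binomial with a smaller mean.

Put $t=100|S|(1+\Delta^{5/4}s)$. Using $L^5\le\Delta^{1/8}$ and $1+z\ge z^{9/10}$, we get
$$\frac{\mathrm e\,a}{t}\le\frac{\Delta^{9/8}s}{(\Delta^{5/4}s)^{9/10}}=s^{1/10}.$$
Hence each of the two counts exceeds $t$ with probability at most $(\mathrm e\,a/t)^t\le s^{10|S|}$. There are at most $s^{-2|S|}$ sets of size $|S|$, and $\sum_{1\le j\le n/3}(j/n)^{8j}=O(n^{-8})$. A union bound over the $O(n^3)$ starting indices finishes the proof. ∎

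### 3.4 Proof of Proposition 3.2

Work on the events of Lemmas 3.3 and 3.4, with (R1) in force and initial degrees at most $L$.

**1. All edges are recent.** Suppose that degrees are at most $\Delta$ up to index $i$. By Lemma 3.3(c), no edge stays in place for $L\Delta n$ rewirings. Hence every edge present at some index in $[i-\Delta n,i]$ belongs to $F_i$. Since $2N\Delta^{5/4}\le n$, (3.1) gives (R3). It remains to show that no degree reaches $\Delta$.

**2. A vertex of large degree has many neighbours of large degree.** Suppose that $\deg(x)\ge k_{j+1}$ at index $i$, and put $I=[i-L^2k_jn,\,i]$.

During $I$, the vertex $x$ gains at most $4L^3k_j\le k_{j+1}/4$ ends. As its initial degree is at most $L$, the period $I$ starts after index $0$. Moreover, at least $k_{j+1}/2$ ends stay at $x$ throughout $I$.

Cut $I$ into $L$ blocks of $Lk_jn$ rewirings. By Lemma 3.3(b), the edge of each such end is left in place during at least one block. So in some block at least $L^3k_j/2$ edges at $x$ are left in place.

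Among these edges, consider those whose other endpoint has degree at most $k_j$ throughout the block. By Lemma 3.3(c), applied to two-edge paths through $x$, they all lead to the same vertex. So there are at most $k_j$ of them. Consequently, at least $k_0$ edges join $x$ to vertices whose degree exceeds $k_j$ at some index in $I$.

**3. Peeling.** Suppose that some degree first reaches $\Delta$ at index $i$. Put $T_{201}=0$ and $T_j=T_{j+1}+L^2k_jn$, so that $T_0\le\Delta n$. Let $S_j$ be the set of vertices with degree at least $k_j$ at some index in $[i-T_j,i]$. Then $\emptyset\ne S_{201}\subset\dots\subset S_0$, and Parts 1 and 2 give
$$e_{F_i}(S_j)\ge\tfrac12k_0|S_{j+1}|. \tag{3.2}$$

To bound $|S_0|$, cut $[i-T_0,i]$ into at most $CL\Delta/k_0$ pieces of at most $\lfloor k_0/8L\rfloor n$ rewirings. By Lemma 3.3(a), each vertex of $S_0$ has degree at least $k_0/2$ at the start of some piece. At any index there are at most $4m/k_0$ such vertices. Thus $|S_0|/n\le L^2\Delta/k_0^2\le\frac13$, and
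$$\Delta^{5/4}|S_0|/n\le k_0^{1/4}L^{1811}\le k_0^{1/3}.$$
Now (3.1) and (3.2) give $|S_j|\ge k_0^{1/2}|S_{j+1}|$ for all $j$. Therefore $|S_0|\ge k_0^{201/2}>n$, a contradiction. ∎

## 4 Proofs: Complete clustering

The theorems rest on the following statement.

**Proposition 4.1 [No premature trapping].** *Under (2.2) with $\beta_0=4\cdot10^7$, uniformly over regular initial states,*
$$\mathbb P(N\le\tau\le2N)=O(n^{-5}).$$

Section 4.1 constructs a weight $\varphi$ on the vertices. Section 4.2 shows that $N$ steps force a large weight of vertices to flip. Section 4.3 shows that trapping within $2N$ steps allows only a small weight to flip. Section 4.4 completes the proofs.

### 4.1 Set-up and weight function

Fix a regular initial state, with opinion classes $V_0,V_1$ and degrees $k(x)$. During $2N$ steps both opinions keep more than $n/(2L)+1$ holders. So $\tau\le2N$ means that no discordant edge is left.

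In that case every initially discordant edge has been rewired or has an endpoint that flipped. We may therefore assume that
$$D_0\le4N\Delta\le4n/\Delta. \tag{4.1}$$

We use the Azuma–Hoeffding inequality in the following form.

> **(AH)** Let $Z$ be an adapted process with $Z_0=0$ and increments bounded by $C\Delta$. Then w.o.p. $Z$ stays within $n^{3/5}$ of its compensator during the first $5N$ increments.

This holds because $N\Delta^2\le n$. Put
$$\zeta=\frac\alpha{32},\qquad K=\frac{2\cdot10^5(1+r)}{\alpha}.$$

**Lemma 4.2 [Weight function].** *After possibly exchanging the names of the opinions, there is a function $\varphi\colon V_0\to[0,1]$ with $\sum_x\varphi(x)\ge cn/\Delta$ and the following property. With $w(x,y)=\min\{\varphi(y),4\varphi(x)\}$,*
$$\sum_{y}w(x,y)\ge\big[(1-\zeta)k(x)+K\big]\varphi(x)\qquad\forall\,x\in V_0, \tag{4.2}$$
*where the sum runs over the initial edges $xy$ inside $V_0$, with multiplicity.*

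*Proof.* For $i\in\{0,1\}$ and $\varphi\in[0,1]^{V_i}$ define, with $0/0=0$,
$$Q_i(\varphi)=\sum_{xy\subset V_i}\frac{4\varphi(x)\varphi(y)}{\varphi(x)+\varphi(y)}-\sum_{x\in V_i}\big[(1-\zeta)k(x)+K\big]\varphi(x).$$
By (2.2) and (R1) we have $Kn\le\zeta m/2$. Together with (4.1) this gives
$$Q_0(1)+Q_1(1)=2\zeta m-2D_0-Kn\ge\zeta m.$$
So we may assume that $Q_0(1)\ge\zeta m/2$.

Let $\varphi$ maximise the continuous function $Q_0$. Since $Q_0(\varphi)\le\Delta\sum_x\varphi(x)$, the first claim follows. If $\varphi(x)>0$, then the partial derivative of $Q_0$ in that coordinate is nonnegative:
$$\sum_y\frac{4\varphi(y)^2}{(\varphi(x)+\varphi(y))^2}\ge(1-\zeta)k(x)+K.$$
Multiply by $\varphi(x)$ and use $4ab^2/(a+b)^2\le\min\{b,4a\}$ to obtain (4.2). ∎

Write $\varphi(S)=\sum_{x\in S}\varphi(x)$, and let $U$ be the set of vertices of $V_0$ that flip at least once. Since $\varphi\le1$, there is a set $V^*\subset V_0$ with
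$$|V^*|\ge cn/\Delta,\qquad\varphi\ge c/\Delta\ \text{ on }V^*. \tag{4.3}$$

### 4.2 Seeding

The activity may initially lie where $\varphi$ vanishes. We show that it must spread to $V^*$.

**Lemma 4.3 [Seeding].** *W.o.p., if $N\le\tau\le2N$, then $\varphi(U)\ge n^{3/4}$.*

*Proof.* W.o.p. no vertex gains more than $\Delta$ edges in $2N$ steps. We stop the chain if this fails, so that all degrees are at most $2\Delta$.

**1. Attempts.** An *attempt* consists of a centre $x$, a type, and up to three marked edges at $x$. It is *promoted* by the step prescribed in the table. It is *destroyed* by any other step that rewires a marked edge or flips an endpoint of a marked edge. Each vertex is the centre of at most one live attempt.

| Type | $\eta(x)$ | Marked edges | Prescribed step | Next type |
|---|---|---|---|---|
| a | 1 | one discordant | a rewiring has target $x$; mark the new edge | b |
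| b | 1 | one discordant, one concordant | a rewiring has target $x$; mark the new edge | 2 |
| 1 | 1 | two discordant, one concordant | the first discordant edge is rewired with root $x$ | 2 |
| 2 | 1 | one discordant, two concordant | $x$ flips along the discordant edge; unmark it | 3 |
| 3 | 0 | two discordant | the first is rewired with root $x$ and a target $z\in V^*$ that has not yet flipped | 4 |
| 4 | 0 | one discordant, and $xz$ | $x$ flips along the discordant edge; unmark it | 5 |
| 5 | 1 | $xz$ | $z$ flips along $xz$ | success |

A live attempt is destroyed at the next step with probability at most $5\Delta/D_t$. If its type is in $\{1,\dots,5\}$, then it is promoted with probability at least $c/(\Delta D_t)$. For type 3 this uses (4.3) and $2N\le|V^*|/2$. One step affects at most $C\Delta$ attempts, so (AH) applies to all counts below.

For $i\in\{1,\dots,5\}$, let $A_i$ count the attempts that ever have type $i$, and let $P_i$ count those promoted from type $i$. Put
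$$\Lambda_i=\sum_{t<\tau\wedge 2N}\frac{\#\{\text{live attempts of type $i$ at time }t\}}{D_t}.$$
A live attempt contains a discordant edge, so none is live at time $\tau\le2N$. By (AH), on this event,
$$P_i\ge c\Lambda_i/\Delta-n^{3/5},\qquad A_i-P_i\le5\Delta\Lambda_i+n^{3/5}.$$
Hence
$$P_i\ge c\Delta^{-2}A_i-2n^{3/5}. \tag{4.4}$$

In Parts 2 and 3 we start attempts in such a way that
$$\max\{A_1,A_2,A_3\}\ge cn/\Delta^9. \tag{4.5}$$
Given this, (4.4) yields at least $cn/\Delta^{19}$ successes. Different successes are first flips of different vertices of $V^*$. Therefore $\varphi(U)\ge cn/\Delta^{20}\ge n^{3/4}$.

**2. The case $D_0\le\alpha N/4$.** On $\{\tau\ge N\}$, w.o.p. there are at least $\alpha N/2$ rewirings, and each lowers $D_t$ by one. So at least $\alpha N/(8\Delta)$ flips must raise $D_t$.

After such a flip, the flipped vertex $x$ has at least one concordant edge and at least two discordant edges. If $x$ is not then the centre of a live attempt, start one of type 1 or 3, according to its opinion. Otherwise the flip was a prescribed step of the attempt at $x$, which happens at most twice per attempt. Thus at least $\alpha N/(24\Delta)$ attempts are started, and (4.5) holds.

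**3. The case $D_0>\alpha N/4$.** At time $0$, start an attempt of type a at every vertex of $V_1$ with a discordant edge. There are at least $D_0/\Delta\ge cn/\Delta^3$ of them. Put $T=2\lfloor D_0/(200\Delta)\rfloor$. By (4.1), $cn/\Delta^3\le T\le N$.

During the first $T$ steps we have $D_t\ge0.98D_0$. At each of these steps, an attempt of type a or b is promoted with probability between $\alpha/(4n)$ and $2L/n$. Its probability of leaving its type is therefore at most
$$\frac{5\Delta}{0.98D_0}+\frac{2L}n\le\frac1{10T}.$$
By (AH), for both types and all $t\le T$, the number of live attempts is at least $\frac9{10}$ of the number that have entered the type by time $t$, minus $n^{3/5}$.

Hence the first $T/2$ steps produce at least $cT(n/\Delta^3)/n\ge cn/\Delta^6$ attempts of type b. The next $T/2$ steps then produce at least $cT(n/\Delta^6)/n\ge cn/\Delta^9$ attempts of type 2. This proves (4.5). ∎

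### 4.3 Waking up the seed-bank

**Lemma 4.4 [Wake-up].** *Outside an event of probability $O(n^{-5})$, if $\tau\le2N$, then $\varphi(U)\le Cn^{3/5}$.*

*Proof.* **1. Postponed targets.** Give each edge a Poisson clock of rate $2(1+r)$. Every ring carries an independent label, consisting of a uniformly chosen end and of the word "vote" or "rewire", with probabilities $1-\alpha$ and $\alpha$. If the edge is discordant, then the vertex at the chosen end flips or acts as root, accordingly.

Between two of its rings an edge influences nothing, so we may postpone the choice of targets. When an edge is rewired with root $x$, record its *pool*, the set of other vertices that share the opinion of $x$ at that moment, and call the edge *pending*. At its next ring, draw the target uniformly from the pool, and then execute the ring. This does not change the law of the sequence of steps.

All rates below refer to the filtration generated by the past rings and labels, the targets drawn so far, and the inspections in Part 2.

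We stop after step $2N+1$, or when some vertex has been drawn as a target more than $600$ times. Pools have size at least $n/(2L)$, so the latter has probability at most $n(5L/\Delta^2)^{601}\le n^{-5}$. Only steps and rings of pending edges change the quantities below, and at most $5N$ of these occur before stopping. We apply (AH) along this sequence.

**2. Status and value.** At its first flip, a vertex $x\in V_0$ with $\varphi(x)>0$ receives status I.

Whenever a vertex $x$ of status I is the root of a rewiring, we inspect whether the next label of that edge is "end at $x$, vote". This has probability $(1-\alpha)/2$. If so, the edge is called the *armed edge* of $x$. The status then evolves as follows.

| Status | $\eta(x)$ | Value $v(x)$ | Changes |
|---|---|---|---|
| I | 1 | $1+\alpha/8$ | to II when $x$ arms an edge; retired when $x$ flips |
| II | 1 | $3/2$ | retired when its armed edge rings; to III when $x$ flips at another ring |
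| III | 0 | $1/2$ | to IV when $x$ flips; retired when its armed edge rings and $x$ does not flip |
| IV | 1 | $1$ | retired when $x$ flips |

A retired vertex has value $0$ forever. Call $x$ *active* if its status is I, II or IV.

Let $x$ be active, and let $f$ be the rate at which it flips along edges other than its own pending armed edge. We claim that
$$f\le k(x)+601,\qquad\text{and $x$ is a root at rate at least }rf. \tag{4.6}$$
Indeed, at most $k(x)+600$ edges are known to be incident to $x$, counting pending edges with root $x$. Each contributes at most $1$ to $f$. The other pending edges number at most $2N$, and each contributes at most $4L/n$, which gives at most $1$ in total. Finally, for every edge counted in $f$, the label "end at $x$, rewire" is conditionally at least $r$ times as likely as "end at $x$, vote".

By (4.6), a vertex of status I arms an edge at rate at least $rf(1-\alpha)/2=\alpha f/2$. The drift of $v(x)$ under the table is thus at least
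$$\begin{array}{ll}
-f(1+\tfrac\alpha8)+\tfrac{\alpha f}2(\tfrac12-\tfrac\alpha8)\ge-f&\text{in status I},\\[2pt]
-f-3(1+r)&\text{in status II},\\[2pt]
-f-2(1+r)&\text{in status IV}.
\end{array}$$
Since $K/2\ge601+3(1+r)$, the drift is at least $-(k(x)+K/2)$ for every active $x$.

In status III the drift is nonnegative. Indeed, the pool of the armed edge consisted of at least $n/(2L)$ vertices with opinion $1$, and at most $2N$ of them have flipped since. So, when the armed edge rings, $x$ flips with probability at least $\frac12$. This is where the seed-bank enters.

**3. Open edges.** An oriented initial edge $(x,y)$ inside $V_0$ is *open* if it has not been rewired and $y$ has not flipped. Let $b_t(x)$ be the sum of $w(x,y)$ over the open edges $(x,y)$.

We add one rule, applied after each update of the table. A vertex with status I–IV is *withdrawn*, i.e., retired by force, as soon as
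$$b_0(x)-b_t(x)>K\varphi(x)/2.$$
By (4.2), every active vertex then satisfies
$$b_t(x)\ge(1-\zeta)\big(k(x)+K/2\big)\varphi(x)>0. \tag{4.7}$$

Let $U_t$ be the set of vertices of $V_0$ that have flipped by time $t$. Define four processes:

- $Y_t=\sum_{x\in U_t}\varphi(x)v(x)$.
- $\mathcal W_t$ is the total amount removed from $Y$ by withdrawals.
- $\mathcal G_t$ increases by $w(x,y)$ when $y$ flips along an open edge $(x,y)$ with $x$ active.
- $\mathcal C_t$ increases by $w(x,y)$ when an open edge $(x,y)$ with $x$ active is rewired.

An open edge with $x$ active is discordant. Hence $\mathcal G$ has drift $\sum_{x\text{ active}}b_t(x)$, and $\mathcal C-2r\mathcal G$ is a martingale. By Part 2 and (4.7),
$$M_t=Y_t+\mathcal W_t+\frac{\mathcal G_t}{1-\zeta}-\Big(1+\frac\alpha8\Big)\varphi(U_t)$$
is a submartingale with $M_0=0$. Both processes have bounded jumps, because withdrawals do not change $Y+\mathcal W$. By (AH), w.o.p. at all times,
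$$M_t\ge-n^{3/5},\qquad\mathcal C_t\le2r\mathcal G_t+n^{3/5}. \tag{4.8}$$

**4. The final balance.** Suppose that $\tau\le2N$ and that no vertex is drawn more than $600$ times. Let time run until all pending edges have rung, and evaluate all processes then.

No vertex has status II or III, since these require a pending edge. No vertex is active, since by (4.7) it would have a discordant edge. Hence $Y=0$. Also $\mathcal G\le\varphi(U)$, because $w(x,y)\le\varphi(y)$ and each $y$ has only one first flip.

It remains to bound $\mathcal W$. A vertex $x$ withdrawn at time $t$ contributes at most
$$\tfrac32\varphi(x)\le\tfrac3K\big(b_0(x)-b_t(x)\big).$$
Consider an edge $(x,y)$ that is no longer open at that time. Either $y\in U$, or the edge was rewired while $y$ had opinion $0$. In the second case $x$ had opinion $1$ and was not yet retired, so the edge is counted in $\mathcal C$.

Next, $w(x,y)+w(y,x)\le5\min\{\varphi(x),\varphi(y)\}$. Since $|U|\le2N$, (R3) for the initial graph gives
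$$\sum_{xy\subset U}\min\{\varphi(x),\varphi(y)\}=\int_0^1e\big(U\cap\{\varphi>s\}\big)\,\mathrm ds\le400\,\varphi(U).$$
Therefore, by (4.8) and the choice of $K$,
$$\mathcal W\le\frac3K\big(2000\,\varphi(U)+\mathcal C\big)\le\frac\alpha{32}\varphi(U)+n^{3/5}.$$
Insert these bounds into (4.8), using $1/(1-\zeta)\le1+\alpha/16$:
$$\Big(1+\frac\alpha8\Big)\varphi(U)\le\Big(1+\frac\alpha{16}+\frac\alpha{32}\Big)\varphi(U)+2n^{3/5}.$$
Thus $\varphi(U)\le64\,n^{3/5}/\alpha$. ∎

### 4.4 Completion of the proofs

*Proof of Proposition 4.1.* On $\{N\le\tau\le2N\}$, the conclusions of Lemmas 4.3 and 4.4 contradict each other for large $n$. All estimates were uniform over regular initial states. ∎

*Proof of Theorem 2.1.* Let $H_n$ be the hitting time of $\{0,n\}$ by the walk $S$ in (2.1). Then $\tau\le H_n$ and $\mathbb E[H_n]\le\beta_n$, so $\tau\le n^3$ w.h.p. Also, w.h.p. the initial state is regular and $D_0$ is of order $n$. Then (4.1) fails at time $0$, so $\tau>2N$.

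Suppose that $2N<\tau\le n^3$ and $\tau<\sigma$. Choose $j$ with $N\le\tau-jN\le2N$. Outside the exceptional event of Proposition 3.2, the state at time $jN$ is regular. By the Markov property and Proposition 4.1, summed over $j\le n^3$, this has probability $O(n^{-2})$. Hence
$$\sigma\le\tau\le H_n\qquad\text{w.h.p.} \tag{4.9}$$

After time $\sigma$, the number of holders of the opinion that was then in the minority is a bounded nonnegative martingale, starting from at most $n/L$. It exceeds $n/\sqrt L$ at time $\tau$ with probability at most $L^{-1/2}$. Since $n/\sqrt L\le n^{1-10^{-8}}$, the claim follows. ∎

*Proof of Theorem 2.2.* By Donsker's theorem, $(S_{\lfloor s\beta_n\rfloor}/n)_{s\ge0}$ converges to $\Theta$. Brownian motion crosses a level immediately after hitting it. So the exit times of $S$ from $(n/L,\,n-n/L)$ and from $(0,n)$, divided by $\beta_n$, both converge to $\mathfrak T$, jointly with the path. By (4.9), $\tau$ lies between them w.h.p. The convergence now follows from (2.1).

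Finally, $H_n/\beta_n$ is bounded in $L^2$, so $\tau/\beta_n$ is uniformly integrable. Hence $\mathbb E[\tau]/\beta_n\to\mathbb E[\mathfrak T]=u(1-u)$. ∎
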